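\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\title[Differentiability and rigidity of conjugacies]{Differentiability and rigidity of conjugacies to algebraic Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the conjugacy between a $C^\infty$ Anosov diffeomorphism and its algebraic model on an infranilmanifold. We prove that if the conjugacy has an invertible derivative on a set of positive volume, then it is a $C^{1+\alpha}$ diffeomorphism. No closeness to the model, irreducibility or information on periodic orbits is assumed. In particular, quasiconformal and $W^{1,d}$ conjugacies are $C^{1+\alpha}$. We also prove that a Taylor expansion at a single point, of a sharp order given by the spectrum of the model, forces the conjugacy to be $C^\infty$.
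\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A diffeomorphism $f$ of a closed connected $d$-manifold $M$ is \textbf{Anosov} if there is an invariant splitting $TM=E^s\oplus E^u$ with $E^s$ uniformly contracted and $E^u$ uniformly expanded. Unless stated otherwise, $f$ is $C^\infty$. An \textbf{algebraic model} of $f$ is an affine map $A$ of an infranilmanifold, with hyperbolic linear part, together with a homeomorphism $h$ such that
$$h\circ f=A\circ h.$$
By Franks \cite{Fr} and Manning \cite{Ma}, every Anosov diffeomorphism of an infranilmanifold has such a model. No example without one is known.

The conjugacy $h$ is H\"older and usually not differentiable. In low dimensions a little regularity gives much more. Conjugacies that are absolutely continuous in both directions are smooth for expanding maps of the circle \cite{SS} and for Anosov diffeomorphisms of surfaces \cite{L}. In higher dimensions this fails, as de la Llave showed on $\mathbb T^4$ (see \S\ref{example}). It is then natural to ask whether weak differentiability is enough. Kalinin, Sadovskaya and Wang answered this for perturbations.

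\begin{theorem}[\cite{KSW1}]\label{local}
Let $A$ be a hyperbolic automorphism of $\mathbb T^d$ and let $f$ be a $C^{1+\text{H\"older}}$ diffeomorphism sufficiently $C^1$-close to $A$. If $h$ or $h^{-1}$ belongs to $W^{1,q}$ for some $q>d$, then $h$ is a $C^{1+\text{H\"older}}$ diffeomorphism.
\end{theorem}

Closeness gives $f$ a dominated splitting into nearly conformal pieces, and on such pieces the measurable derivative of $h$ can be shown to be continuous. Far from $A$ no such splitting is given. The known global results start instead from data at every periodic orbit \cite{DG,W}, or from a conjugacy that is already $C^1$ \cite{KSW2}. A derivative defined almost everywhere says nothing directly about periodic orbits, and to our knowledge the global version of Theorem \ref{local} has been open. We prove it for smooth $f$, under a weaker hypothesis on $h$ and for all algebraic models.

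\begin{thmA}
Let $f$ be an Anosov diffeomorphism with algebraic model $(A,h)$. If $h$ is differentiable with invertible derivative on a set of positive volume, then $h$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$.
\end{thmA}

\begin{remark}\label{alpha}
One can take any $\alpha\in(0,1)$ such that $\lambda_-^{1+\alpha}<\lambda$ whenever $1<\lambda_-<\lambda$ are moduli of eigenvalues of $A$, or both of $A^{-1}$. The proof treats the two foliations separately. A set of positive measure in a single unstable leaf already gives the conclusion along all unstable leaves.
\end{remark}

Invertibility cannot be dropped, because singular conjugacies on $\mathbb T^2$ can have zero derivative almost everywhere. It is automatic in the classical weak classes, which gives the next result.

\begin{thmB}
Let $f$ be an Anosov diffeomorphism with algebraic model $(A,h)$. If $h$ or $h^{-1}$ belongs to $W^{1,d}$, in particular if it is Lipschitz or quasiconformal, then $h$ is a $C^{1+\alpha}$ diffeomorphism. If moreover $M=\mathbb T^d$ and $A$ is an automorphism with characteristic polynomial irreducible over $\mathbb Q$, then $h$ is $C^\infty$.
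\end{thmB}

To prove Theorem A we study wedge products of the differentials of the coordinates of $h$, taken in order of increasing expansion rate. Each product is defined as a current once the previous one is known to be smooth, and it satisfies a linear equation. This spreads smoothness from one open piece of one leaf to all leaves. The fast foliations of $f$ appear at the end as the kernels of these forms.

Several ingredients come from earlier work. Magnifying a conjugacy at a point of differentiability is the device of Mostow and Tukia \cite{T}. Lemma \ref{LY} is a Lasota--Yorke inequality, and the use of contraction of high derivatives to gain regularity goes back to \cite{L}. Treating one layer of the fast flag at a time is the scheme of \cite{Go,GKS}. Functions that are smooth for both conjugate systems are the main tool of \cite{GRH}.

\subsection{Differentiability at a single point}

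In conformal dynamics one point of differentiability is often enough. This is so for M\"obius groups \cite{T}, for expanding maps in dimension one, and for hyperbolic sets on surfaces; see \cite{FP} and its references. We give a version without conformality. Put
$$\kappa(A)=\max\frac{\log\lambda}{\log\lambda'},$$
where $\lambda,\lambda'>1$ range over moduli of eigenvalues of $A$, or both of $A^{-1}$.

\begin{thmC}
Let $f$ be an Anosov diffeomorphism with algebraic model $(A,h)$. Suppose there are a point $x$, a number $s>\kappa(A)$ and a $C^\infty$ local diffeomorphism $p$ at $x$ such that
$$\operatorname{dist}(h(y),p(y))=O(\operatorname{dist}(x,y)^s).$$
Then $h$ is a $C^\infty$ diffeomorphism.
\end{thmC}

The point $x$ is arbitrary. The example in \S\ref{example} shows that $\kappa(A)$ cannot be replaced by a smaller number, and that the conclusion of Theorem A cannot be improved to $C^\infty$ in general.

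\section{Preliminaries}

\subsection{The conjugacy along unstable leaves}

We may pass to a finite cover and to an iterate, so we assume that the model acts on a nilmanifold $\Gamma\backslash N$. We also write $A$ for the linear part. Let $E$ be the unstable subalgebra. The unstable leaves of the model are the orbits of the right action of $\exp E$, which is free and minimal.

Let $W(z)$ be the unstable leaf of $f$ through $z$. For $y\in W(z)$ define $H(z,y)\in E$ by $h(y)=h(z)\exp H(z,y)$. On a torus this is just $h(y)-h(z)$. The map $H(z,\cdot):W(z)\to E$ is a homeomorphism, and
\begin{equation}\label{equiv}
H(fz,fy)=AH(z,y).
\end{equation}
If $O$ is a nonempty open subset of a leaf, minimality shows that $f^n(O)$ is $\varepsilon$-dense in $M$ for all large $n$. By Baire's theorem $O$ contains points with dense forward orbit.

Write $E=\bigoplus_\lambda E_\lambda$, where $E_\lambda$ corresponds to the eigenvalues of modulus $\lambda$. Then $[E_\lambda,E_\mu]\subset E_{\lambda\mu}$. We use $E_{>\lambda}$ and $E_{\ge\lambda}$ for the partial sums.

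\begin{definition}
A \emph{pair} $(F,F')$ consists of $A$-invariant subspaces with $E_{>\lambda}\subset F'\subset F\subset E_{\ge\lambda}$ for some $\lambda$. Two points $z,y$ of a leaf lie in the same \emph{$F$-level} if $H(z,y)\in F$.
\end{definition}

For a pair we write $\pi:E\to E/F'$ for the projection. Both subspaces are ideals and $[E,F]\subset F'$. Hence, by the Campbell--Hausdorff formula, if $y,y'\in W(z)$ lie in the same $F$-level then
\begin{equation}\label{add}
\pi H(z,y')-\pi H(z,y)=\pi H(y,y').
\end{equation}

Fix a Riemannian metric. Let $D_z\subset W(z)$ be the closed disc of a small fixed radius about $z$, with the leafwise exponential chart. These charts depend continuously on $z$ in the $C^\infty$ topology. After taking an iterate and reducing the radius, $f^{-1}$ maps $D_{fz}$ into $D_z$ with derivative of norm at most $1/2$ in the charts. We also assume $\|A^{-1}|E\|<1$.

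We will use Journ\'e's theorem \cite{J}: a map that is uniformly $C^{k+\alpha}$ along the stable and the unstable leaves, with $0<\alpha<1$, is $C^{k+\alpha}$.

\subsection{Forms and currents on the leaves}

All forms below live on unstable leaves and take values in a finite-dimensional normed space $Y$. We write $f_*=(f^{-1})^*$. For a form $\Theta$ on $D_z$, let $\|\Theta\|_r$ be its $C^r$ norm in the chart, with derivatives measured as multilinear maps. Let $|\Theta|$ be the norm of its coefficients in the dual of the space of compactly supported $C^1$ functions.

\begin{lemma}\label{LY}
Given $\Lambda>0$, for every large $r$ there is $C$ with the following property. If $\Theta$ is smooth on $D_z$ and $Q:Y\to Y$ is linear with $\|Q\|\le\Lambda$, then on $D_{fz}$
$$\|Qf_*\Theta\|_r\le\tfrac12\|\Theta\|_r+C|\Theta|.$$
\end{lemma}

\begin{proof}
The chain rule gives $\|f_*\Theta\|_r\le2^{-r}\|\Theta\|_r+C_r\|\Theta\|_{r-1}$. Since $C^r$ embeds compactly in $C^{r-1}$, we have $\|\Theta\|_{r-1}\le\varepsilon\|\Theta\|_r+C_\varepsilon|\Theta|$ for each $\varepsilon>0$. Take $r$ with $\Lambda2^{-r}\le1/4$, and then $\varepsilon$ with $\Lambda C_r\varepsilon\le1/4$.
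\end{proof}

\begin{definition}
An \emph{equivariant family} $T=(T_z)_{z\in M}$ consists of forms $T_z$ on $D_z$ with distribution coefficients, depending continuously on $z$, such that $\sup_z|T_z|<\infty$ and $T_{fz}=Qf_*T_z$ on $D_{fz}$ for a fixed $Q\in GL(Y)$. It is \emph{regular} if the $T_z$ are smooth and $\sup_z\|T_z\|_r<\infty$ for all $r$. An \emph{invariant form} is a regular family whose members agree on overlaps.
\end{definition}

By Arzel\`a--Ascoli, a regular family depends continuously on $z$ in the $C^\infty$ topology. By \eqref{equiv}, the functions $H(z,\cdot)$ form an equivariant family. If $S$ is a closed invariant form, then the currents $d(\pi H(z,\cdot)\otimes S)$ also form an equivariant family, which we denote by $d\pi H\wedge S$.

\begin{lemma}\label{spread}
Let $T$ be an equivariant family and $O$ a small nonempty open subset of a leaf. If $T_z$ is smooth on $O$ for every $z\in O$, then $T$ is regular. If these forms coincide on $O$, then $T$ is an invariant form. If they vanish on $O$, then $T=0$.
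\end{lemma}

\begin{proof}
Choose $z\in O$ with dense forward orbit and put $z_n=f^nz$. For large $n$ we have $f^{-n}D_{z_n}\subset O$, so $T_{z_n}$ is smooth. Lemma \ref{LY} gives $\|T_{z_{n+1}}\|_r\le\frac12\|T_{z_n}\|_r+C$, so these norms are bounded for each $r$. Every point of $M$ is a limit of points $z_n$, and Arzel\`a--Ascoli shows that $T$ is regular. In the other two cases, equivariance gives the stated property on leaf balls of any fixed radius about $z_n$, for $n$ large. The property then passes to the limit.
\end{proof}

\begin{lemma}\label{top}
A real invariant form of top degree that is not identically zero has no zeros.
\end{lemma}

\begin{proof}
Let $\rho\ge0$ be the absolute value of its density with respect to leaf volume, and let $J$ be the unstable Jacobian. Then $\rho$ is continuous on $M$, and $\rho(fy)J(y)=c\rho(y)$ for a constant $c>0$. If $y$ has dense backward orbit, then $\rho(y)>0$, and for $y'\in D_y$
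$$\frac{\rho(y')}{\rho(y)}=\frac{\rho(f^{-n}y')}{\rho(f^{-n}y)}\prod_{j=1}^n\frac{J(f^{-j}y)}{J(f^{-j}y')}.$$
The product is bounded by a uniform constant $C$. The first factor tends to $1$ along times at which $f^{-n}y$ converges to a point where $\rho>0$. Thus $\rho(y')\le C\rho(y)$, and by continuity this holds for all $y\in M$ and $y'\in D_y$. A zero would make the form vanish on an open subset of a leaf, contradicting Lemma \ref{spread}.
\end{proof}

\subsection{The example of de la Llave}\label{example}

Let $A_1,A_2\in SL(2,\mathbb Z)$ have eigenvalues $\lambda_1,\lambda_2>1$, and let $A_2e=\lambda_2e$ with $e\neq0$. Put $\tau(x)=\cos2\pi x_1$. Following \cite{L}, consider the Anosov diffeomorphism
$$f(x,y)=(A_1x,\ A_2y+\tau(x)e)$$
of $\mathbb T^4$. It is conjugate to $A=A_1\times A_2$ by the volume preserving map
$$h(x,y)=(x,\ y+\varphi(x)e),\qquad\varphi=\sum_{n\ge0}\lambda_2^{-n-1}\,\tau\circ A_1^n.$$
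The $n$-th term has frequency comparable to $\lambda_1^n$. So $h$ is $C^s$ for $s<\log\lambda_2/\log\lambda_1$, and is not $C^s$ for larger $s$. If $\lambda_2<\lambda_1$, then $h$ is not $C^1$. If $\lambda_2>\lambda_1$, then $h$ is a $C^s$ diffeomorphism for every $1\le s<\kappa(A)$, but it is not $C^\infty$.

\section{Proof of results}

\begin{thmA}
Let $f$ be an Anosov diffeomorphism with algebraic model $(A,h)$. If $h$ is differentiable with invertible derivative on a set of positive volume, then $h$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$.
\end{thmA}

\begin{proof}
By Journ\'e's theorem and the symmetry between $f$ and $f^{-1}$, it suffices to show that $h$ is uniformly $C^{1+\alpha}$ along unstable leaves, with invertible leafwise derivative.

The unstable foliation is absolutely continuous \cite[Chapter 6]{BS}. So some leaf contains a set of positive measure of points $z$ at which $H(z,\cdot)$ has an invertible derivative. By the theorems of Lusin and Egorov, this set contains a compact set $K$ of positive measure, lying in one chart, on which the derivative is continuous and the first order expansion is uniform. For $z\in K$ and $y$ close to $z$ we then have
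\begin{equation}\label{lip}
|y-z|\le C|H(z,y)|.
\end{equation}
In particular $h(K)$ has positive Haar measure in its leaf.

Let $B$ be the unit ball of $E$. The left translates of the sets $\exp(A^{-n}B)$ are the balls of a quasi-metric on $\exp E$ for which Haar measure is doubling. So the Lebesgue density theorem holds for them \cite[Chapter I]{St}. Fix $x\in K$ such that $h(x)$ is a density point of $h(K)$, and put
$$x_n=f^nx,\qquad D_n=D_{x_n},\qquad G_n=f^n(K)\cap D_n.$$
The density of $H(x_n,f^nK)=A^nH(x,K)$ in any fixed ball of $E$ tends to one. Hence $G_n$ is $\delta_n$-dense in $D_n$, with $\delta_n\to0$.

Let $L$ be the affine approximation of $H(x,\cdot)$ at $x$. The choice of $K$ gives
\begin{equation}\label{diff}
H(z,y)=L(y)-L(z)+o(|y-z|)\qquad\text{as }y,z\to x,\ z\in K.
\end{equation}
Below, $O$ is a neighborhood of $x$ in $W(x)$, which we shrink finitely many times.

\begin{definition}
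An invariant ideal $F\subset E$ is \emph{adapted} if there are a closed real invariant form $\Omega_F$ and smooth coordinates $(w,v)\in\mathbb R^{\operatorname{codim}F}\times\mathbb R^{\dim F}$ on $O$, centered at $x$, such that:
\begin{itemize}
\item[i)] $\Omega_F=dw$ on $O$, where $dw$ is the wedge product of the differentials of the coordinates $w$;
\item[ii)] two points of $O$ lie in the same $F$-level exactly when they have the same $w$.
\end{itemize}
A pair $(F,F')$ is \emph{smooth} if $F$ is adapted and $d\pi H\wedge\Omega_F$ is regular.
\end{definition}

The space $E$ is adapted, with $\Omega_E=1$. If $(F,F')$ is smooth, then the $v$-derivatives of $\pi H(x,\cdot)$ are smooth functions of $(w,v)$. By \eqref{add}, the $F/F'$-valued map
\begin{equation}\label{t}
t(w,v)=\pi H\big((w,0),(w,v)\big)
\end{equation}
is then smooth. Moreover, for $z\in O$ the difference $\pi H(z,\cdot)-t$ depends only on $w$.

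\begin{lemma}\label{next}
If $(F,F')$ is smooth, then $F'$ is adapted.
\end{lemma}

\begin{proof}
The derivative of $H(x,\cdot)$ at $x$ is invertible and sends the tangent space of $\{w=0\}$ into $F$, hence onto $F$. So $\partial_vt(x)$ is onto, and $(w,t)$ extends to a coordinate system near $x$. By \eqref{add}, the level sets of $(w,t)$ are the $F'$-levels.

Put $S_0=\Omega_F$ and $S_q=d\pi H\wedge S_{q-1}$, with values in $(E/F')^{\otimes q}$. Since $\pi H(z,\cdot)-t$ depends only on $w$, we find inductively that
$$S_q=dt\wedge\dots\wedge dt\wedge dw\quad\text{on }O.$$
By Lemma \ref{spread}, $S_q$ is a closed invariant form, so the next term is defined. On $O$ it takes values in the invariant subspace $\bigwedge^q(F/F')$. Applying Lemma \ref{spread} to its image in the quotient shows that it does so everywhere. For $q=\dim F/F'$ this subspace is a line, and a multiple of $S_q$ is the required form $\Omega_{F'}$.
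\end{proof}

The next lemma produces smooth pairs by magnification at $x$.

\begin{lemma}\label{zoom}
Let $(F,F')$ be a pair with $F$ adapted. Suppose that for large $n$ there are smooth maps $\varphi_n:D_n\to Y$ and linear maps $P_n:F\to Y$ such that:
\begin{itemize}
\item[a)] $\varphi_{n+1}=Q_n\varphi_n\circ f^{-1}$, where the $Q_n$ are linear and bounded;
\item[b)] the $P_n$ are bounded and have a limit point $P$ with kernel $F'$;
\item[c)] $\varphi_n(y)-\varphi_n(z)-P_nH(z,y)\to0$, uniformly for $z\in G_n$ and $y\in D_n$ in the $F$-level of $z$.
\end{itemize}
Then $(F,F')$ is smooth.
\end{lemma}

\begin{proof}
Put $\Theta_n=d\varphi_n\wedge\Omega_F$. By a) and the invariance of $\Omega_F$, Lemma \ref{LY} gives, for each large $r$,
\begin{equation}\label{rec}
a_{n+1}\le\tfrac12a_n+C|\Theta_n|,\qquad a_n=\|\Theta_n\|_r.
\end{equation}

We first describe the limits of these forms. Suppose that along a subsequence $x_n\to x_\infty$ and $\Theta_n/b_n\to\Theta$ uniformly in the charts, for some numbers $b_n>0$. By Lemma \ref{spread}, the interior points of $D_{x_\infty}$ where $\Omega_F\ne0$ are dense in $D_{x_\infty}$. Let $y$ be one of them.

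For large $n$ we have $f^{-n}D_n\subset O$. So $\Omega_F$ is decomposable and nonzero on $D_n$, and its kernel is tangent to the $F$-levels. Near $y$ these foliations converge in the $C^\infty$ topology to the kernel foliation of $\Omega_F$ on $D_{x_\infty}$.

The form $\Theta_n$ determines the restriction of $d\varphi_n$ to the kernel. Hence near $y$ the restrictions of $d\varphi_n/b_n$ converge uniformly to a $1$-form $\beta$ along the limit foliation, with $\Theta=\beta\wedge\Omega_F$. Let $\gamma$ be a short smooth curve near $y$ in a leaf of the limit foliation. It is a $C^1$ limit of curves $\gamma_n\subset D_n$ that start in $G_n$ and lie in $F$-levels. By c),
\begin{equation}\label{int}
\int_\gamma\beta=\lim b_n^{-1}\big(P_nH(\gamma_n(0),\gamma_n(1))+o(1)\big).
\end{equation}

We claim that $(a_n)$ is bounded. Otherwise there are infinitely many $n$ for which $a_{n+1}$ exceeds all the earlier terms, and $a_{n+1}\to\infty$ along them. For these $n$, \eqref{rec} gives $|\Theta_n|\ge a_{n+1}/2C$. With $b_n=a_{n+1}$, a subsequence of $\Theta_n/b_n$ therefore converges uniformly to some $\Theta\ne0$. But \eqref{int} gives $\beta=0$ near every $y$ as above. So $\Theta$ vanishes on a dense set, a contradiction.

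Thus $(\Theta_n)$ is bounded in every $C^r$. Take $b_n=1$ and a subsequence along which $P_n\to P$, $x_n$ converges, and $\Theta_n$ converges in $C^\infty$. Near a point $y$ as above, $\beta$ is smooth, and \eqref{int} reads
$$\int_\gamma\beta=PH(\gamma(0),\gamma(1)).$$
Now $P$ induces an injection of $F/F'$. By \eqref{add}, for $z$ near $y$ the map $\pi H(z,\cdot)$ is locally the sum of a smooth map and a map constant on the leaves of the kernel foliation. Hence $d\pi H\wedge\Omega_F$ is smooth near $y$, and it is regular by Lemma \ref{spread}.
\end{proof}

\begin{lemma}\label{flag}
There is a flag $E=F_0\supset F_1\supset\dots\supset F_m=0$ of adapted subspaces, containing every $E_{\ge\lambda}$, such that each $(F_{i-1},F_i)$ is a smooth pair. If $\lambda$ is the least modulus on $F_{i-1}$, then $\|A^n\|\le C\lambda^n$ on $F_{i-1}/F_i$ for all $n\in\mathbb Z$.
\end{lemma}

\begin{proof}
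Suppose that $F=F_{i-1}$ is adapted and $E_{>\lambda}\subsetneq F\subset E_{\ge\lambda}$. On $F\cap E_\lambda$ write $A^{-1}=\lambda^{-1}R\exp Z$, where $R$ has bounded positive and negative powers, and $Z$ is nilpotent and commutes with $R$. Let $k\ge0$ be the largest integer with $Z^k\ne0$. Put
$$\sigma_n=\|A^{-n}|F\|,\qquad P_n=\sigma_n^{-1}A^{-n}|F.$$
Every limit point of $P_n$ has kernel $F_i:=\ker Z^k\oplus E_{>\lambda}$. Since $Z$ induces zero on $F/F_i$, the norm bound holds there.

Set $\varphi_n=\sigma_n^{-1}L\circ f^{-n}$. Conditions a) and b) of Lemma \ref{zoom} hold. To check c), let $z\in K$ and $y$ lie in the same $F$-level, with $f^nz,f^ny\in D_n$. Then $|H(z,y)|\le C\sigma_n$ by \eqref{equiv}, so $|y-z|\le C\sigma_n$ by \eqref{lip}. Now \eqref{diff} gives
$$\varphi_n(f^ny)-\varphi_n(f^nz)=\sigma_n^{-1}H(z,y)+o(1)=P_nH(f^nz,f^ny)+o(1).$$
So $(F,F_i)$ is smooth, and $F_i$ is adapted by Lemma \ref{next}.
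\end{proof}

Write $\Omega_i=\Omega_{F_i}$, and let $\pi_i$ be the projection to $E/F_i$. The following lemma is needed only when $A$ has Jordan blocks.

\begin{lemma}\label{jordan}
Each pair $(E_{\ge\lambda},E_{>\lambda})$ is smooth.
\end{lemma}

\begin{proof}
Let $F_a=E_{\ge\lambda}$ and $F_b=E_{>\lambda}$. We show by induction on $j-i$ that $(F_i,F_j)$ is smooth for $a\le i<j\le b$. The case $j-i=1$ is Lemma \ref{flag}, so let $j-i\ge2$.

Use the coordinates $(w,t,v)$ given by Lemma \ref{next} for the pair $(F_i,F_{i+1})$. Thus $t(y)-t(z)=\pi_{i+1}H(z,y)$ on each $F_i$-level. Put
$$u(w,t,v)=\pi_jH\big((w,0,0),(w,t,v)\big)\in F_i/F_j.$$
Split $F_i/F_j=Y_1\oplus Y_2$ with $Y_2=F_{j-1}/F_j$, and write
$$u(w,t,v)=\chi(w,t,v)+\Phi_1(w,t)+\Phi_2(w,t),$$
where $\chi(w,t,0)=0$ and $\Phi_l$ takes values in $Y_l$. The map $\chi$ is smooth because $(F_{i+1},F_j)$ is smooth. The map $\Phi_1$ is smooth because $(F_i,F_{j-1})$ is smooth.

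Apply \eqref{diff} to the points $z=(w,t,v)\in K$ and $(w,t',v)$, and subtract the increment of $\chi$. This gives a linear map $\ell$ with values in $Y_2$ such that
$$\Phi_2(w,t')-\Phi_2(w,t)=\ell(t'-t)+o(|t'-t|)\qquad\text{as }z\to x,\ t'\to0.$$
Define the smooth map $\psi=\chi+\Phi_1+\ell t$. If $z\in K$ and $y$ lie in the same $F_i$-level, then the error
$$\psi(y)-\psi(z)-\pi_jH(z,y)$$
lies in $Y_2$ and has size $o(|t(y)-t(z)|)$. If also $f^nz,f^ny\in D_n$, then $|t(y)-t(z)|\le C\lambda^{-n}$ by the norm bound on $F_i/F_{i+1}$. Since $\|A^n\|\le C\lambda^n$ on $Y_2$, Lemma \ref{zoom} applies to $\varphi_n=A^n\psi\circ f^{-n}$ and $P_n=\pi_j|F_i$.
\end{proof}

So far the forms $\Omega_i$ might vanish away from $x$. We exclude this by descending from the top degree.

\begin{lemma}\label{zeros}
Each $\Omega_i$ is decomposable and has no zeros. The kernels $N_i=\ker\Omega_i$ are nested, and there are continuous fiberwise isomorphisms
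$$X:F_{i-1}/F_i\longrightarrow N_{i-1}/N_i$$
that conjugate $A$ to $Df$. The derivative of $\pi_iH(z,\cdot)$ vanishes along $N_i$ and equals $a$ along $X(a)$.
\end{lemma}

\begin{proof}
Decomposability is a closed condition that holds on every $f^n(O)$, so it holds everywhere. The form $\Omega_m$ has no zeros by Lemma \ref{top}.

Suppose that $\Omega_i$ has no zeros, and let $e_1,\dots,e_q$ be a basis of $F_{i-1}/F_i$. In the coordinates of Lemma \ref{next} we have $\Omega_{i-1}=dw$ and $\Omega_i=dt_1\wedge\dots\wedge dt_q\wedge dw$ on $O$. The form $S_{q-1}$ of that lemma takes values in $\bigwedge^{q-1}(F_{i-1}/F_i)$, which we identify with the dual of $F_{i-1}/F_i$. After normalization it gives smooth forms $R_a$, linear in $a\in F_{i-1}/F_i$, such that on $O$
\begin{equation}\label{contract}
R_a=\iota_{X(a)}\Omega_i,\qquad\Omega_{i-1}=\pm\,\iota_{X(e_1)}\cdots\iota_{X(e_q)}\Omega_i.
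\end{equation}
Here $X(a)$ is the constant field in the direction $a$ of the coordinate $t$.

By invariance, \eqref{contract} holds on every $f^n(O)$, with $X$ transported by the rule $X_{fy}\circ A=Df\circ X_y$. Since $\Omega_i$ has no zeros, the solvability of \eqref{contract} for $X$ is a closed condition. Hence it holds everywhere. The first equation determines $X$ modulo $N_i$, continuously on $M$ and smoothly along leaves, and the transport rule holds everywhere.

The identities of currents
$$d\pi_iH\wedge\Omega_i=0,\qquad d\pi_iH\wedge R_a=a\,\Omega_i$$
hold on $O$, so they hold everywhere by Lemma \ref{spread}. Contract the first with a smooth local field representing $X(a)$ and use the second. We find that the distributional derivative of $\pi_iH(z,\cdot)$ along this field is $a$. Consequently the time $s$ map of its flow adds $sa$ to the continuous map $\pi_iH(z,\cdot)$.

If $X(a)\in N_i$ at some point, we can choose a representing field that vanishes there. Its flow fixes that point, which forces $a=0$. So $X$ is injective modulo $N_i$. By \eqref{contract}, $\Omega_{i-1}$ has no zeros and its kernel is spanned by $N_i$ and the image of $X$.
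\end{proof}

It remains to differentiate each component of $H$ in the slower directions. Let $\alpha$ be as in Remark \ref{alpha}.

\beg{lemma}\label{taylor}
At every $z\in M$, the map $H(z,\cdot)$ has a first order expansion with remainder at most $C|y-z|^{1+\alpha}$, where $C$ does not depend on $z$.
\end{lemma}

\begin{proof}
Fix $\lambda$ and let $F_a=E_{\ge\lambda}$. Let $h_z$ be the $E_\lambda$-component of $H(z,\cdot)$. The form $\Omega_a$ is closed, decomposable and without zeros. So each $z$ is the center of leaf coordinates $(w,v)$, of uniform size and with uniform bounds, in which $N_a$ is tangent to the sets where $w$ is constant. By Lemma \ref{jordan}, $h_z(w,v)-h_z(w,0)$ is smooth with uniform bounds. It remains to expand $\Phi_z(w)=h_z(w,0)$.

If $\lambda$ is the least modulus there is nothing to prove. Otherwise let $\lambda_-$ be the preceding modulus. By Lemmas \ref{flag} and \ref{zeros}, $\|Df^n\|\le Cn^m\lambda_-^n$ on $E^u/N_a$ for $n\ge1$. Let $g_z$ be the map induced by $f$ in the coordinate $w$. After passing to an iterate, there are $\nu>1$ and $\rho>0$ such that
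$$\|Dg_z\|\le\nu\ \text{ on }\{|w|\le\rho\},\qquad\|A^{-1}|E_\lambda\|\le\nu^{-1-\alpha}.$$
By \eqref{equiv}, $A\Phi_z=\Phi_{fz}\circ g_z+\tau_z$, where $\tau_z$ is uniformly $C^2$ and $\tau_z(0)=0$.

Put $g^k=g_{f^{k-1}z}\circ\dots\circ g_z$. On $\{|w|\le\rho\nu^{-k}\}$ we have $\|Dg^k\|\le\nu^k$ and $\|D^2g^k\|\le C\nu^{2k}$. For $|w|\le\rho\nu^{-n}$, iteration gives
$$\Phi_z(w)=\sum_{k<n}A^{-k-1}\tau_{f^kz}(g^kw)+A^{-n}\Phi_{f^nz}(g^nw).$$
The series $\ell=\sum_{k\ge0}A^{-k-1}D(\tau_{f^kz}\circ g^k)(0)$ converges. If $\rho\nu^{-n-1}<|w|\le\rho\nu^{-n}$, then
\begin{align*}
|\Phi_z(w)-\ell w|&\le C\Big(\sum_{k<n}\nu^{(1-\alpha)k}|w|^2+\sum_{k\ge n}\nu^{-\alpha k}|w|+\nu^{-(1+\alpha)n}\Big)\\
&\le C'|w|^{1+\alpha}.\qedhere
\end{align*}
\end{proof}

A map with uniform first order expansions of this kind at all points is $C^{1+\alpha}$. So $h$ is uniformly $C^{1+\alpha}$ along unstable leaves. By Lemma \ref{zeros}, its leafwise derivative sends $N_i$ into $F_i$ and induces $X^{-1}$ on the successive quotients. It is therefore invertible, and Theorem A follows.
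\end{proof}

For the last assertion of Theorem B we use a result of Kalinin, Sadovskaya and Wang, in the following special case.

\begin{theorem}[\cite{KSW2}]\label{boot}
Let $A$ be an irreducible hyperbolic automorphism of $\mathbb T^d$ and $f$ a $C^\infty$ diffeomorphism. A conjugacy between them that is a $C^{1+\alpha}$ diffeomorphism is $C^\infty$.
\end{theorem}

\begin{thmB}
If $h$ or $h^{-1}$ belongs to $W^{1,d}$, then $h$ is a $C^{1+\alpha}$ diffeomorphism. If moreover $M=\mathbb T^d$ and $A$ is an irreducible automorphism, then $h$ is $C^\infty$.
\end{thmB}

\begin{proof}
A homeomorphism $g$ of class $W^{1,d}$ between $d$-manifolds is differentiable almost everywhere and sends null sets to null sets \cite[Chapters 2 and 4]{HK}. The set where its derivative exists and is singular also has null image. So the set where $Dg$ exists and is invertible has an image of full volume, and it has positive volume itself. On that image $g^{-1}$ has an invertible derivative. Whether $g=h$ or $g=h^{-1}$, Theorem A applies. The last assertion follows from Theorem \ref{boot}.
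\end{proof}

\section{Differentiability at a single point}

When the expansion has high enough order, all the coordinates of $h$ can be magnified at once.

\begin{thmC}
Suppose that $\operatorname{dist}(h(y),p(y))=O(\operatorname{dist}(x,y)^s)$ for some point $x$, some $s>\kappa(A)$ and some $C^\infty$ local diffeomorphism $p$ at $x$. Then $h$ is a $C^\infty$ diffeomorphism.
\end{thmC}

\begin{proof}
Restrict $p$ to $W(x)$, use exponential coordinates at $h(x)$, and project to $E$. This gives a smooth map $\psi$ with
$$H(x,y)=\psi(y)+O(|y-x|^s).$$
Since $s>1$, the derivative $D\psi(x)$ is invertible, and $|y-x|\le C|H(x,y)|$ near $x$. Put $x_n=f^nx$. By \eqref{equiv}, the points of $f^{-n}D_{x_n}$ lie within $C\|A^{-n}|E\|$ of $x$. So the maps $\varphi_n=A^n\psi\circ f^{-n}$ satisfy
$$\sup_{D_{x_n}}|\varphi_n-H(x_n,\cdot)|\le C\,\|A^n|E\|\,\|A^{-n}|E\|^s\longrightarrow0,$$
because $s>\kappa(A)$. In particular they are uniformly bounded, and by Lemma \ref{LY} they are bounded in every $C^r$.

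Hence $H(z,\cdot)$ is smooth on $D_z$ for any limit point $z$ of $(x_n)$. By the Campbell--Hausdorff formula, $H(y,\cdot)$ is smooth near $z$ for all nearby $y$ in the leaf. Lemma \ref{spread} now shows that $h$ is uniformly $C^\infty$ along unstable leaves.

The pullback by $h$ of the Haar volume form of $\exp E$ is an invariant form of top degree that is nonzero at $x$. It has no zeros by Lemma \ref{top}. The same arguments apply to the stable leaves, and Journ\'e's theorem finishes the proof.
\end{proof}

\begin{remark}
If $A$ is diagonalizable over $\mathbb C$, the same proof works with the remainder $o(\operatorname{dist}(x,y)^{\kappa(A)})$. If in addition $\kappa(A)=1$, an invertible derivative at one point already makes $h$ a $C^\infty$ diffeomorphism.
\end{remark}

In Theorem A the set of positive measure is used only to obtain a dense family of good levels in Lemma \ref{zoom}. We do not know whether this can be avoided when $\kappa(A)>1$.

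\begin{problem}
Does Theorem A hold when $h$ is only assumed to have an invertible derivative at one point?
\end{problem}

\end{document}
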